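\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\usepackage{enumerate}

\newcommand{\bigo}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\allowdisplaybreaks

\begin{document}

\title[Hypersurface restrictions of arithmetic spherical harmonics]{The hypersurface restriction problem for arithmetic spherical harmonics on $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

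\begin{abstract}
An $L^2$-normalized Laplace eigenfunction of frequency $\lambda$ may vanish on a totally geodesic hypersurface, and its $L^2$-norm there may be as large as $\lambda^{1/4}$. We show that the joint eigenfunctions of the left and right Hecke operators on $S^3$ behave very differently: the mean square of every such eigenfunction on every great sphere lies between $1/2$ and an absolute constant. Their $L^2$-norms are also bounded on every smooth compact surface whose Gauss curvature vanishes nowhere. These bounds are unconditional, lose no factor $\lambda^{\varepsilon}$, and require nothing arithmetic of the surface. In codimension two boundedness fails: the restrictions to a fixed rational great circle have unbounded norms.
\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

Let $M$ be a compact Riemannian manifold and let $\Psi$ be an $L^2$-normalized eigenfunction of its Laplacian, with eigenvalue $\lambda^2\geq 1$. One way to measure the concentration of $\Psi$ is to restrict it to a hypersurface $\Sigma$. Following work of Reznikov \cite{Reznikov} on hyperbolic surfaces, Burq, G\'erard, and Tzvetkov \cite{BGT} proved that
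\begin{equation}\label{local}
\|\Psi|_{\Sigma}\|_{L^2}\ll \lambda^{1/4}.
\end{equation}
This is attained when $M$ is a round sphere and $\Sigma$ is a great sphere. There is no general lower bound, since $\Psi$ may vanish on $\Sigma$. A random wave, on the other hand, has $\|\Psi|_\Sigma\|_{L^2}\asymp 1$. The restriction problem for arithmetic eigenfunctions (see Sarnak's letter \cite{Sarnak}) asks how close Hecke eigenfunctions come to this behavior.

Two kinds of results are known. The first applies to arbitrary totally geodesic hypersurfaces and saves a small power over \eqref{local}. Marshall \cite{Marshall} obtained the exponent $\frac{3}{14}+\varepsilon$ for geodesic segments on compact arithmetic hyperbolic surfaces, and Hou \cite{Hou} obtained a power saving for totally geodesic surfaces in compact arithmetic hyperbolic $3$-manifolds. The second kind reaches a much smaller exponent, but only on special arithmetic submanifolds, where the norm is a moment of $L$-functions. Ghosh, Reznikov, and Sarnak \cite{GRS} treated the imaginary axis in the modular surface in this way. Building on work of Ali and of Magee \cite{Magee}, Sanchez Garza \cite{SG} proved the bound $O_{D,\varepsilon}(\lambda^\varepsilon)$ for Hecke eigenfunctions on $S^2$ restricted to great circles whose poles are CM points of discriminant $D$.

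The ideal statement would cover arbitrary hypersurfaces and lose nothing at all. Results of this strength are known on flat tori. Bourgain and Rudnick \cite{BR} proved $\|\Psi|_\Sigma\|_{L^2}\asymp_\Sigma 1$ at high frequency for analytic hypersurfaces of nonvanishing curvature in $\mathbb{T}^2$ and $\mathbb{T}^3$. See \cite{GZZ} for recent work on the upper bound in higher dimensions, and \cite{HZ} for totally geodesic submanifolds. In this paper we prove such a result on $S^3$, a manifold on which \eqref{local} is sharp.

We view $S^3$ as the group of Hamilton quaternions of norm $1$. Let
$$\bigo=\Z\qi+\Z\qj+\Z\qk+\Z\,\frac{1+\qi+\qj+\qk}{2}$$
be the Hurwitz order, and let $\bigo(n)=\{\alpha\in\bigo:|\alpha|^2=n\}$. For odd $n$, the left and right Hecke operators are
$$(L_n\Psi)(g)=\frac{1}{24\sqrt n}\sum_{\alpha\in\bigo(n)}\Psi\Big(\frac{\alpha g}{\sqrt n}\Big),\qquad
(R_n\Psi)(g)=\frac{1}{24\sqrt n}\sum_{\alpha\in\bigo(n)}\Psi\Big(\frac{g\alpha}{\sqrt n}\Big).$$
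The two families come from the two factors of $\mathrm{SO}(4)=(S^3\times S^3)/\{\pm1\}$. They are self-adjoint and commute with each other and with the Laplacian. By a \emph{Hecke eigenfunction on $S^3$} we mean a Laplace eigenfunction that is invariant under left and right multiplication by $\bigo^\times$ and is an eigenfunction of every $L_n$ and every $R_n$. These functions give an orthonormal basis of $L^2(\bigo^\times\backslash S^3/\bigo^\times)$. Sup norms of Hecke eigenfunctions on $S^3$ were studied by Blomer and Michel \cite{BM} and by Steiner \cite{Steiner}. We know of no earlier improvement of \eqref{local} for them.

Throughout, spheres and their submanifolds carry their Riemannian probability measures. Our main result is as follows.

\begin{theorem}\label{MainTheorem}
There is an absolute constant $C$ such that the following holds for every $L^2$-normalized Hecke eigenfunction $\Psi$ on $S^3$.
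\begin{enumerate}[(1)]
\item For every great sphere $\Sigma\subset S^3$,
$$\tfrac12\leq \|\Psi|_\Sigma\|_{L^2}^2\leq C.$$
\item Let $\Sigma\subset S^3$ be a smooth compact surface, possibly with boundary, whose intrinsic Gauss curvature vanishes nowhere. Then
$$\|\Psi|_\Sigma\|_{L^2}\ll_\Sigma 1,$$
and the same implied constant serves for all images of $\Sigma$ under isometries of $S^3$.
\end{enumerate}
\end{theorem}

It is suggested in \cite[\S1]{SG} that large values of Hecke eigenfunctions at arithmetic points should make their restrictions to arithmetic geodesics of $S^2$ larger than those of random waves. By Theorem \ref{MainTheorem}, nothing of the kind happens on great spheres of $S^3$. It does happen on great circles.

\begin{theorem}\label{GeodesicTheorem}
Let $\gamma=\{e^{\qi t}:t\in\R\}\subset S^3$. For every sufficiently large $\ell$, there is an $L^2$-normalized Hecke eigenfunction $\Psi$ on $S^3$ of degree $2\ell$ with $\|\Psi|_\gamma\|_{L^2}^2\gg\log \ell$.
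\end{theorem}

\begin{remarks}$ $
\begin{enumerate}[(1)]
\item The proof of Theorem \ref{MainTheorem} goes as follows. The function $\Psi$ is a matrix coefficient of two Hecke eigenfunctions $\psi_1,\psi_2$ on $S^2$. Each $\psi_i$ defines a probability measure on the space of oriented great circles of $S^2$, which records where its mass travels. We reduce the upper bounds to the statement that this measure has dimension strictly greater than $1$ in an $L^2$ sense, uniformly at all scales (Theorem \ref{Nonconcentration}). Amplification and a count of rational points on $S^3$ give dimension $1$ up to logarithms. A large sieve inequality gives the strict inequality, which makes the sum over all scales converge.

\item The amplifier is that of Iwaniec and Sarnak \cite{IS}. The use of Hecke operators to bound the mass near one geodesic goes back to Bourgain and Lindenstrauss \cite{BL}; see also \cite{Marshall} and \cite{HH}. Here we need to bound the total mass near many geodesics at once. We count forms with biased Hecke eigenvalues by Linnik's device of raising a sum over primes to a high power, which Duke and Kowalski \cite{DK} adapted to automorphic forms.

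\item If $\kappa_1,\kappa_2$ are the principal curvatures of $\Sigma$, the hypothesis in (2) is $1+\kappa_1\kappa_2\neq0$. It holds for all convex surfaces and for all small $C^2$ perturbations of a great sphere. On a round sphere of radius $\theta\in(0,\pi)$, the proof gives $\|\Psi|_\Sigma\|^2_{L^2}\leq C/\sin\theta$.

\item When $\Sigma$ is the sphere of pure quaternions, $\|\Psi|_\Sigma\|_{L^2}^2$ is a weighted first moment of central values of triple product $L$-functions (see \cite{BSP}). We do not use this interpretation, which is why $\Sigma$ need not be arithmetic.

\item We do not treat flat surfaces such as the Clifford torus, and we prove no lower bound in (2). We also do not remove the CM hypothesis from the theorem of \cite{SG} on $S^2$. That would require a pointwise version of Theorem \ref{Nonconcentration}.
\end{enumerate}
\end{remarks}

Section \ref{Background} collects the known facts that we use. Theorem \ref{MainTheorem} is proved in Section \ref{Proof}, and Theorem \ref{GeodesicTheorem} in Section \ref{ProofGeodesic}. Implied constants are absolute unless indicated otherwise.

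\section{Background}\label{Background}

\subsection{Hecke operators on \texorpdfstring{$S^2$}{S2}}\label{HeckeS2}

Identify $S^2$ with the set of pure quaternions of norm $1$. A nonzero quaternion $\alpha$ acts on it by the rotation $\alpha\cdot\xi=\alpha\xi\alpha^{-1}$, and on functions by $\rho(\alpha)f(\xi)=f(\alpha^{-1}\cdot\xi)$. Let $H_\ell$ be the space of spherical harmonics of degree $\ell$, and let $\rho_\ell$ be the restriction of $\rho$ to $H_\ell$. This representation is irreducible of dimension $2\ell+1$, with character
\begin{equation}\label{character}
\chi_\ell(\cos\theta+\xi\sin\theta)=\frac{\sin((2\ell+1)\theta)}{\sin\theta}\qquad(\xi\in S^2).
\end{equation}

For odd $n$ we have $|\bigo(n)|=24\sigma(n)$, where $\sigma(n)$ is the sum of the divisors of $n$. Put
$$T_n=\frac{1}{24\sqrt n}\sum_{\alpha\in\bigo(n)}\rho(\alpha).$$
These operators on $L^2(S^2)$ are self-adjoint, preserve nonnegativity, and satisfy
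\begin{equation}\label{HeckeRelation}
T_mT_n=\sum_{e\mid(m,n)}T_{mn/e^2}.
\end{equation}
They vanish on the orthogonal complement of the $\bigo^\times$-invariant functions, and $T_n$ multiplies constants by $\sigma(n)/\sqrt n$. A \emph{Hecke eigenfunction on $S^2$} is a nonzero $\bigo^\times$-invariant $\psi\in H_\ell$ with $T_n\psi=\lambda_\psi(n)\psi$ for all odd $n$.

Let $\ell\geq1$. By Eichler \cite{Eichler} and Jacquet--Langlands \cite{JL} (see also \cite[\S2.1]{SG}), the $\lambda_\psi(n)$ are the normalized Hecke eigenvalues of a newform of weight $2\ell+2$, level $2$, and trivial character, and they determine $\psi$ up to a scalar. In particular $\psi$ is a multiple of a real-valued function. We write $\pi_\psi$ for the corresponding cuspidal representation of $\GL_2$ over $\Q$. Deligne's theorem \cite{Deligne} gives, for odd primes $p$,
\begin{equation}\label{Deligne}
|\lambda_\psi(p^a)|\leq a+1.
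\end{equation}

We also need two analytic facts. The first is Sogge's estimate \cite{Sogge}
\begin{equation}\label{Sogge}
\|\phi\|_{6}\ll k^{1/6}\|\phi\|_2\qquad(\phi\in H_k,\ k\geq1).
\end{equation}
The second is the Funk--Hecke formula: an operator on $L^2(S^2)$ with kernel $f(\langle\xi,\zeta\rangle)$ acts on $H_k$ as the scalar $\frac12\int_{-1}^1f(t)P_k(t)\,dt$, where $P_k$ is the Legendre polynomial. Since $P_k(1)=1$ and $|P_k'|\leq k(k+1)/2$ on $[-1,1]$, we have
\begin{equation}\label{Legendre}
P_k(t)\geq 1-\tfrac12k(k+1)(1-t).
\end{equation}
We write $B(\xi,r)=\{\zeta\in S^2:|\xi-\zeta|\leq r\}$, using Euclidean distance. For $r\leq2$ this cap has measure $r^2/4$, and $1-\langle\xi,\zeta\rangle\leq r^2/2$ on it.

\subsection{Spherical harmonics on \texorpdfstring{$S^3$}{S3}}\label{HarmonicsS3}

Write $d=2\ell+1$. By the Peter--Weyl theorem, the formula
$$\iota(u\otimes v)(g)=\sqrt d\int_{S^2}u(\xi)\,(\rho(g)v)(\xi)\,d\xi$$
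defines an isometry $\iota$ from $H_\ell\otimes H_\ell$ onto the space of spherical harmonics of degree $2\ell$ on $S^3$. For $g_1,g_2\in S^3$ it satisfies
\begin{equation}\label{equivariance}
\iota(u\otimes v)(g_1^{-1}gg_2)=\iota(\rho(g_1)u\otimes\rho(g_2)v)(g).
\end{equation}
As $\bigo(n)$ is stable under quaternion conjugation, $\iota$ carries $T_n\otimes1$ to $L_n$ and $1\otimes T_n$ to $R_n$. A Hecke eigenfunction on $S^3$ has even degree because $-1\in\bigo^\times$. Since Hecke eigenfunctions on $S^2$ are determined by their eigenvalues, we obtain the following description.

\begin{proposition}\label{Tensor}
Up to scalars of modulus $1$, the $L^2$-normalized Hecke eigenfunctions on $S^3$ are the functions $\iota(\psi_1\otimes\psi_2)$, where $\ell\geq0$ and $\psi_1,\psi_2\in H_\ell$ are real-valued $L^2$-normalized Hecke eigenfunctions on $S^2$.
\end{proposition}

Under the diagonal action of $S^3$ we have the Clebsch--Gordan decomposition
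$$H_\ell\otimes H_\ell=\bigoplus_{k=0}^{2\ell}V_k,\qquad V_k\cong H_k.$$
The flip $u\otimes v\mapsto v\otimes u$ acts on $V_k$ as $(-1)^k$. We write $\Pi_k$ for the orthogonal projection onto $V_k$.

\subsection{Sectorial harmonics}

Let $\ell\geq1$, and let $J_1,J_2,J_3$ be the self-adjoint angular momentum operators on $H_\ell$. Then $\sum_aJ_a^2=\ell(\ell+1)$. The same identity for $V_k$ gives
\begin{equation}\label{Casimir}
2\sum_{a=1}^3J_a\otimes J_a=k(k+1)-2\ell(\ell+1)\quad\text{on }V_k.
\end{equation}
For $\xi\in S^2$, let $v_\xi$ be a unit eigenvector of $\sum_a\xi_aJ_a$ with eigenvalue $\ell$. This is the sectorial harmonic concentrated along the oriented great circle with pole $\xi$, and it is unique up to a phase. Up to phases, $\rho(g)v_\xi=v_{g\cdot\xi}$ and $\overline{v_\xi}=v_{-\xi}$. Let $p_\xi$ be the orthogonal projection onto the line through $v_\xi$. We use the standard identities for spin coherent states (see \cite{Lieb}):
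\begin{equation}\label{coherent}
|\langle v_\xi,v_\zeta\rangle|^2=\Big(\frac{1+\langle\xi,\zeta\rangle}{2}\Big)^{2\ell},\qquad
d\int_{S^2}p_\xi\,d\xi=1,\qquad
d\int_{S^2}\xi_a\,p_\xi\,d\xi=\frac{J_a}{\ell+1}.
\end{equation}
The last two hold up to constants by Schur's lemma. The constants follow from the first identity and
\begin{equation}\label{beta}
\frac d2\int_{-1}^1\Big(\frac{1+t}2\Big)^{2\ell}dt=1,\qquad
\frac d2\int_{-1}^1(1-t)\Big(\frac{1+t}2\Big)^{2\ell}dt=\frac1{\ell+1}.
\end{equation}

\subsection{The large sieve}

Let $\mathfrak F_n(Q)$ be the set of cuspidal automorphic representations $\pi$ of $\GL_n$ over $\Q$ with analytic conductor at most $Q$ and with unitary central character trivial on $\R_{>0}$. Write $q_\pi$ for the conductor of $\pi$ and $\lambda_\pi(m)$ for the Dirichlet coefficients of $L(s,\pi)$.

\begin{theorem}[{\cite[Thm.~1.1 and the first remark after it]{TZ}}]\label{LargeSieve}
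For $X,Q\geq1$, $\varepsilon>0$, and complex numbers $c_m$,
$$\sum_{\pi\in\mathfrak F_n(Q)}\Big|\sum_{\substack{m\leq X\\(m,q_\pi)=1}}\lambda_\pi(m)c_m\Big|^2\ll_{n,\varepsilon}(XQ)^\varepsilon\big(X+Q^{n^2+3n}\big)\sum_{m\leq X}|c_m|^2.$$
\end{theorem}

For a Hecke eigenfunction $\phi$ on $S^2$ of degree $k\geq1$, put $\pi_\phi^{(1)}=\pi_\phi$ and let $\pi^{(2)}_\phi=\mathrm{Ad}(\pi_\phi)$ be the Gelbart--Jacquet lift \cite{GJ}.

\begin{lemma}\label{Lifts}
Let $a\in\{1,2\}$. The representation $\pi_\phi^{(a)}$ of $\GL_{a+1}$ is cuspidal and determines $\phi$ up to a scalar. It has trivial central character, is unramified at odd primes, and has analytic conductor $O(k^2)$. Its Dirichlet coefficient at an odd prime $p$ is $\lambda_\phi(p^a)$.
\end{lemma}

\begin{proof}
Only the first sentence, for $a=2$, needs comment. Suppose that $\pi_{\phi'}\cong\pi_\phi\otimes\chi$. Comparing central characters gives $\chi^2=1$. If $\chi$ were ramified at a prime $p$, then $p^2$ would divide the conductor of $\pi_\phi\otimes\chi$, which is $2$. So $\chi$ is trivial. Thus $\pi_\phi$ has no nontrivial self-twist, and $\mathrm{Ad}(\pi_\phi)$ is cuspidal by \cite{GJ}. By \cite[Thm.~4.1.2]{Ramakrishnan}, $\mathrm{Ad}(\pi_\phi)$ determines $\pi_\phi$ up to a twist, and we have just seen that the twist is trivial.
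\end{proof}

\subsection{Averages over hypersurfaces}

The following is the $L^2$ estimate for generalized Radon transforms with nonvanishing rotational curvature. It is a local statement, so it holds on manifolds.

\begin{theorem}[{\cite[Ch.~XI, \S3.1]{Stein}}]\label{Radon}
Let $M$ be a compact Riemannian $n$-manifold and let $b\in C^\infty(M\times M)$. Let $\Phi$ be a smooth real function defined near the support of $b$, and suppose that
$$\det\begin{pmatrix}0&\nabla_y\Phi\\ \nabla_x\Phi&\nabla_x\nabla_y\Phi\end{pmatrix}\neq0\quad\text{wherever }\Phi=0.$$
Then the operator with kernel $b(x,y)\,\delta_0(\Phi(x,y))$, where $\delta_0$ is the Dirac mass, is bounded from $L^2(M)$ to the $L^2$-Sobolev space of order $(n-1)/2$.
\end{theorem}

\section{Proof of Theorem \ref{MainTheorem}}\label{Proof}

\subsection{Setup}

The theorem is trivial for constant $\Psi$. By Proposition \ref{Tensor}, we may therefore assume that $\Psi=\iota(\psi_1\otimes\psi_2)$, where $\ell\geq1$ and $\psi_1,\psi_2\in H_\ell$ are real-valued $L^2$-normalized Hecke eigenfunctions.

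To a real-valued unit vector $\psi\in H_\ell$ we attach the numbers
$$w_k(\psi)=d\,\|\Pi_k(\psi\otimes\psi)\|^2,\qquad W(\psi)=\sum_{k=0}^{2\ell}\frac{w_k(\psi)}{2k+1},$$
with $w_k(\psi)=0$ for $k>2\ell$. We also attach to it the function and the measure on $S^2$ given by
$$F_\psi(\xi)=\sqrt d\,|\langle\psi,v_\xi\rangle|,\qquad d\mu_\psi(\xi)=F_\psi(\xi)^2\,d\xi.$$
This is the Husimi measure of $\psi$. It is a probability measure by \eqref{coherent}, and it is invariant under $\xi\mapsto-\xi$ because $\psi$ is real. Finally, put
$$Q_\psi(r)=(\mu_\psi\times\mu_\psi)\big(\{(\xi,\zeta):|\xi-\zeta|\leq r\}\big).$$
The arithmetic input to the upper bounds is the following estimate, which we prove in Sections \ref{Amplification}--\ref{Final}.

\begin{theorem}\label{Nonconcentration}
Let $\eta=1/5000$. For every real-valued $L^2$-normalized Hecke eigenfunction $\psi$ on $S^2$ of positive degree and every $r>0$, we have $Q_\psi(r)\ll r^{1+\eta}$.
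\end{theorem}

\subsection{\texorpdfstring{$L^2$}{L2}-restriction norm formulae}

We expand the restricted norm in two ways. The first gives the lower bound.

\begin{proposition}\label{LowerBound}
For all unit vectors $u_1,u_2\in H_\ell$ and every great sphere $\Sigma$, we have $\|\iota(u_1\otimes u_2)|_\Sigma\|_{L^2}^2\geq\frac12$.
\end{proposition}

\begin{proof}
Every great sphere has the form $g_0S^2$ with $g_0\in S^3$. By \eqref{equivariance}, after rotating $u_1$ we may assume that $\Sigma=S^2$. Write $g=\cos\theta+\xi\sin\theta$, so that $dg=\frac2\pi\sin^2\theta\,d\theta\,d\xi$ and $\Sigma=\{\theta=\pi/2\}$. By separation of variables, $\iota(V_k)$ consists of the functions $f_k(\theta)Y(\xi)$ with $Y\in H_k$, where
$$f_k(\theta)=(\sin\theta)^k\,C^{k+1}_{2\ell-k}(\cos\theta)$$
and $C^{s}_n$ is the Gegenbauer polynomial. Restrictions with different $k$ are orthogonal on $\Sigma$. Hence
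$$\|\iota(u_1\otimes u_2)|_\Sigma\|_{L^2}^2=\sum_{k=0}^{2\ell}\omega_k\|\Pi_k(u_1\otimes u_2)\|^2,\qquad
\omega_k=\frac{f_k(\pi/2)^2}{\frac2\pi\int_0^\pi f_k(\theta)^2\sin^2\theta\,d\theta}.$$
We have (see \cite[\S4.7]{Szego})
$$|C^s_{2j}(0)|=\frac{\Gamma(j+s)}{j!\,\Gamma(s)},\qquad
\int_{-1}^1C_n^s(t)^2(1-t^2)^{s-1/2}\,dt=\frac{\pi2^{1-2s}\,\Gamma(n+2s)}{n!\,(n+s)\Gamma(s)^2}.$$
With the duplication formula, these give for $0\leq i\leq\ell$
$$\omega_{2i}=\frac{2\ell+1}{2}\cdot\frac{\Gamma(\ell+i+1)\,\Gamma(\ell-i+\frac12)}{\Gamma(\ell+i+\frac32)\,\Gamma(\ell-i+1)}.$$
Thus $\omega_0=1$, and for $i<\ell$
$$\frac{\omega_{2i+2}}{\omega_{2i}}=\frac{(\ell+i+1)(\ell-i)}{(\ell+i+\frac32)(\ell-i-\frac12)}>1.$$
So $\omega_k\geq1$ for all even $k$. The sum of the $V_k$ with $k$ even is the space of symmetric tensors. Therefore
\[\|\iota(u_1\otimes u_2)|_\Sigma\|_{L^2}^2\geq\Big\|\frac{u_1\otimes u_2+u_2\otimes u_1}{2}\Big\|^2=\frac{1+|\langle u_1,u_2\rangle|^2}{2}.\qedhere\]
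\end{proof}

In the second expansion we pair each $\psi_i$ with itself. For a finite positive measure $\nu$ on $S^3$, put
$$\rho_k(\nu)=\int_{S^3}\rho_k(g)\,d\nu(g),\qquad\|\nu\|_*=\sup_{k\geq0}\,(2k+1)\|\rho_k(\nu)\|_{\mathrm{op}}.$$
The quantity $\|\nu\|_*$ is unchanged by left translation, right translation, and inversion. It is therefore invariant under all isometries of $S^3$.

\begin{proposition}\label{NormFormula}
We have $\displaystyle\int_{S^3}|\Psi|^2\,d\nu\leq\|\nu\|_*\sqrt{W(\psi_1)W(\psi_2)}$.
\end{proposition}

\begin{proof}
Since $\psi_1$ and $\psi_2$ are real,
$$|\Psi(g)|^2=d\,\big\langle(\rho(g)\otimes\rho(g))(\psi_2\otimes\psi_2),\psi_1\otimes\psi_1\big\rangle.$$
Decompose both tensors along the $V_k$ and integrate. We get
$$\int_{S^3}|\Psi|^2\,d\nu\leq\sum_{k=0}^{2\ell}\|\rho_k(\nu)\|_{\mathrm{op}}\sqrt{w_k(\psi_1)w_k(\psi_2)},$$
and the Cauchy--Schwarz inequality finishes the proof.
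\end{proof}

\subsection{Fourier coefficients of surface measures}

\begin{proposition}\label{SurfaceMeasure}
Let $\nu$ be the probability measure of a surface $\Sigma\subset S^3$. If $\Sigma$ is a round sphere of radius $\theta$, then $\|\nu\|_*\leq1/\sin\theta$. If $\Sigma$ is as in Theorem \ref{MainTheorem}(2), then $\|\nu\|_*<\infty$.
\end{proposition}

\begin{proof}
A round sphere is a translate of a conjugacy class. For a conjugacy class, Schur's lemma and \eqref{character} show that $(2k+1)\rho_k(\nu)$ is the scalar $\sin((2k+1)\theta)/\sin\theta$. This proves the first claim.

For the second, extend $\Sigma$ slightly past its boundary if it has one. We first consider a measure $\nu'=b\,\delta_0(\varphi)\,dg$, where $\varphi$ is a local signed distance function to the extended surface and $b\geq0$ is a smooth cutoff with small support. The operator
$$Uf(x)=\int_{S^3} f(xg)\,d\nu'(g)$$
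has the form considered in Theorem \ref{Radon}, with $\Phi(x,y)=\varphi(x^{-1}y)$.

Suppose that $\varphi(g_0)=0$, where $g_0=x_0^{-1}y_0$. Use coordinates $x=x_0e^{-X}$ and $y=x_0e^Yg_0$, where $X,Y$ are pure quaternions. The function $\varphi_0(Z)=\varphi(e^Zg_0)$ is $\varphi$ written in normal coordinates at $g_0$. Since $\frac12[X,Y]=X\times Y$, the Baker--Campbell--Hausdorff formula gives
$$\Phi=\varphi_0\big(X+Y+X\times Y+O(|X|^3+|Y|^3)\big).$$
Choose an orthonormal basis $e_1,e_2,e_3=e_1\times e_2$ with $\nabla\varphi_0(0)=e_3$ and with $e_1,e_2$ principal directions. Up to sign, the determinant in Theorem \ref{Radon} at $X=Y=0$ equals
$$\det\Big(\frac{\partial^2\Phi}{\partial X_i\partial Y_j}\Big)_{1\leq i,j\leq2}=\det\begin{pmatrix}\kappa_1&1\\-1&\kappa_2\end{pmatrix}=1+\kappa_1\kappa_2.$$
By the Gauss equation this is the Gauss curvature, so it is nonzero. Hence $U$ gains one derivative in $L^2$. By \eqref{equivariance}, $U$ acts on the harmonics of degree $2k$ as $1\otimes\rho_k(\nu')$. It follows that $\|\nu'\|_*<\infty$.

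If $\Sigma$ is closed, a partition of unity writes $\nu$ as a finite sum of such measures $\nu'$, and we are done. If $\Sigma$ has a boundary, we get only $\nu\leq\sum\nu'$. Since Proposition \ref{NormFormula} will be used only to bound $\int|\Psi|^2\,d\nu$ from above, in that case we take $\nu$ in the statement, and below, to be this smooth majorant $\sum\nu'$.
\end{proof}

\subsection{Reduction to non-concentration}

It remains to bound $W(\psi)$. The next result holds for arbitrary real spherical harmonics. It shows that $Q_\psi$ controls both the small and the large values of $k$.

\begin{proposition}\label{Reduction}
Let $\psi\in H_\ell$ be a real-valued unit vector and let $K\geq1$. Then
$$\sum_{k\leq K}w_k(\psi)\ll\begin{cases}K^2\,Q_\psi(2/K)&\text{if }K\leq\sqrt{\ell+1},\\[2pt] \ell\,Q_\psi\big(3K/(\ell+1)\big)&\text{if }K\geq\sqrt{\ell+1}.\end{cases}$$
\end{proposition}

\begin{proof}
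Suppose first that $K\leq\sqrt{\ell+1}$. Define an equivariant map $\beta:H_\ell\otimes H_\ell\to L^2(S^2)$ by
$$\beta(u)(\xi)=d\,\langle u,v_\xi\otimes\overline{v_\xi}\rangle.$$
It sends $V_k$ into $H_k$, and $\beta(\psi\otimes\psi)=F_\psi^2$. The operator $\beta\beta^*$ has kernel $d^2|\langle v_\xi,v_\zeta\rangle|^2$. By the Funk--Hecke formula it acts on $H_k$ as $d\,b_k$, where
$$b_k=\frac d2\int_{-1}^1\Big(\frac{1+t}2\Big)^{2\ell}P_k(t)\,dt\geq1-\frac{k(k+1)}{2(\ell+1)}$$
by \eqref{Legendre} and \eqref{beta}. So the component of $F_\psi^2$ in $H_k$ has squared norm $b_kw_k(\psi)$, and $b_k\geq\frac14$ for $k\leq K$.

Let $S_rf(\xi)$ be the mean of $f$ over $B(\xi,r)$, and take $r=1/K$. By \eqref{Legendre}, the eigenvalue of $S_r$ on $H_k$ is at least $\frac12$ for $k\leq K$. Hence
$$\sum_{k\leq K}w_k(\psi)\ll\|S_r(F_\psi^2)\|_2^2=\frac{16}{r^4}\iint|B(\xi,r)\cap B(\zeta,r)|\,d\mu_\psi(\xi)\,d\mu_\psi(\zeta)\leq\frac{4}{r^2}\,Q_\psi(2r).$$

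Now suppose that $K\geq\sqrt{\ell+1}$, and put $r=3K/(\ell+1)$. The operator
$$A=d^2\iint_{|\xi+\zeta|\leq r}p_\xi\otimes p_\zeta\,d\xi\,d\zeta$$
is nonnegative and commutes with the diagonal action. So it acts on each $V_k$ as a scalar $a_k\geq0$. As $\mu_\psi$ is even,
$$Q_\psi(r)=\langle A(\psi\otimes\psi),\psi\otimes\psi\rangle=\frac1d\sum_ka_kw_k(\psi).$$
By \eqref{coherent} and \eqref{Casimir}, on $V_k$ we have
$$d^2\iint|\xi+\zeta|^2\,p_\xi\otimes p_\zeta\,d\xi\,d\zeta=2+\frac{2\sum_aJ_a\otimes J_a}{(\ell+1)^2}=\frac{k(k+1)+2(\ell+1)}{(\ell+1)^2}.$$
For $k\leq K$ this is at most $4K^2/(\ell+1)^2=\frac49r^2$. The indicator function of $|\xi+\zeta|\leq r$ is at least $1-|\xi+\zeta|^2/r^2$. Hence $a_k\geq\frac59$ for $k\leq K$, which gives the second bound.
\end{proof}

\subsection{Amplification}\label{Amplification}

We begin the proof of Theorem \ref{Nonconcentration}. Fix $\psi$ as in that theorem, and write $F=F_\psi$ and $\mu=\mu_\psi$. Since $Q_\psi$ is nondecreasing and at most $1$, it suffices to treat $r=1/K$, where $K$ is an integer larger than an absolute constant.

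Choose a maximal $r$-separated set $\{\xi_j\}$ in $S^2$, and a measurable partition of $S^2$ into cells $E_j\subset B(\xi_j,r)$. Put $\mu_j=\mu(E_j)$, and number the cells so that $\mu_1\geq\mu_2\geq\cdots$. Each $\xi_i$ is within $3r$ of only $O(1)$ of the $\xi_j$, so
\begin{equation}\label{Qcells}
Q_\psi(r)\leq\sum_{|\xi_i-\xi_j|\leq3r}\mu_i\mu_j\ll\sum_j\mu_j^2.
\end{equation}
For $J\geq1$, define
$$m(J)=\sum_{j\leq J}\mu_j,\qquad h=\frac1r\sum_{j\leq J}\sqrt{\mu_j}\;\mathbf 1_{B(\xi_j,2r)}.$$
The caps $B(\xi_j,2r)$ have bounded overlap, and the support of $h$ has measure at most $Jr^2$. With H\"older's inequality, this gives
\begin{equation}\label{hnorms}
\|h\|_2^2\ll m(J),\qquad\|h\|_{6/5}^2\ll(Jr^2)^{2/3}m(J),\qquad\|h\|_1^2\ll Jr^2\,m(J).
\end{equation}

Let $N$ be large. By \eqref{HeckeRelation}, $\lambda_\psi(p)^2-\lambda_\psi(p^2)=1$ for odd primes $p$. So there are $a\in\{1,2\}$ and a set $\cP$, containing at least half of the primes in $(N,2N]$, such that $|\lambda_\psi(p^a)|\geq\frac12$ for all $p\in\cP$. We call
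$$\cA=\frac1{|\cP|}\sum_{p\in\cP}T_{p^a}$$
an \emph{amplifier of length $N$}. Note that $|\cP|\gg N/\log N$.

\begin{lemma}\label{Amplify}
For $t\in\{1,2\}$ we have $m(J)\ll\|\cA^th\|_2$.
\end{lemma}

\begin{proof}
We have $\lambda_\psi(n)\langle\psi,v_\xi\rangle=\langle\psi,T_nv_\xi\rangle$. The triangle inequality then gives $|\lambda_\psi(n)|F\leq T_nF$ pointwise. Hence $F\leq2\cA F$, and so $F\leq4\cA^tF$. Let $u$ be the product of $F$ with the indicator function of $\bigcup_{j\leq J}E_j$. Since $\cA$ is self-adjoint and $\|F\|_2=1$,
$$m(J)=\langle F,u\rangle\leq4\langle F,\cA^tu\rangle\leq4\|\cA^tu\|_2.$$

For $f\geq0$, let $f^\sharp=(S_r(f^2))^{1/2}$ be its root mean square on caps of radius $r$. The map $f\mapsto f^\sharp$ preserves the $L^2$-norm, commutes with rotations, and is sublinear by Minkowski's inequality. As $\cA^t$ is a combination of rotations with nonnegative coefficients, $(\cA^tu)^\sharp\leq\cA^t(u^\sharp)$. Finally,
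$$(u^\sharp)^2\leq\frac4{r^2}\sum_{j\leq J}\mu_j\mathbf 1_{B(\xi_j,2r)}\leq4h^2.$$
Therefore $\|\cA^tu\|_2\leq2\|\cA^th\|_2$.
\end{proof}

We shall estimate the right side in two ways, first geometrically and then spectrally.

\subsection{Counting quaternions}

\begin{lemma}\label{Counting}
Let $\xi,\zeta\in S^2$, $M\geq2$, and $\Delta\geq1/M$. The number of nonzero $\alpha\in\bigo$ with
$$|\alpha|\leq M\qquad\text{and}\qquad|\alpha\cdot\xi-\zeta|\leq\Delta$$
is $O(M^4\Delta^2)$. The number of those for which $|\alpha|$ is an integer is $O(M^3\Delta^2\log M)$.
\end{lemma}

\begin{proof}
The conditions imply $|\alpha\xi-\zeta\alpha|\leq M\Delta$. The linear map $\alpha\mapsto\alpha\xi-\zeta\alpha$ has singular values $2,2,0,0$. Indeed, left multiplication by a unit quaternion reduces us to $\zeta=\xi$, and then the map is zero on $\R+\R\xi$ and equals $2\alpha\xi$ on the orthogonal complement. Thus $\alpha$ lies within $M\Delta/2$ of a fixed plane. Since $\bigo$ is a lattice in $\R^4$, the number of such $\alpha$ is $\ll M^2(1+M\Delta)^2\ll M^4\Delta^2$.

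For the second claim, define the height of a rational point $g\in S^3$ to be the least positive integer $q$ with $qg\in\bigo$. If $g\neq g'$ have heights $q,q'$, then
$$|g-g'|^2=2-2\operatorname{Re}(g\overline{g'})$$
is a positive integer multiple of $1/(qq')$. So the points of height at most $X$ are $X^{-1}$-separated. The set
$$\Omega(\Delta)=\{g\in S^3:|g\cdot\xi-\zeta|\leq\Delta\}$$
has measure at most $\Delta^2/4$. Its $(2X)^{-1}$-neighborhood lies in $\Omega(\Delta+X^{-1})$, because $|g\cdot\xi-g'\cdot\xi|\leq2|g-g'|$. Comparing volumes, for $X\geq1$ the number of points of height at most $X$ in $\Omega(\Delta)$ is
$$\ll X^3(\Delta+X^{-1})^2\ll X^3\Delta^2+X.$$
If $|\alpha|$ is an integer, then it equals $eq$, where $q$ is the height of $g=\alpha/|\alpha|$ and $e$ is a positive integer. The pair $(e,g)$ determines $\alpha$. So the number of $\alpha$ is
\[\ll\sum_{e\leq M}\Big(\frac{M^3\Delta^2}{e^3}+\frac Me\Big)\ll M^3\Delta^2+M\log M\ll M^3\Delta^2\log M.\qedhere\]
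\end{proof}

\begin{proposition}\label{Geometric}
For $N\geq\sqrt K$ and $J\geq1$, we have
$$m(J)\ll(\log N)^4\Big(\frac1N+\frac{JN^2}{K^2}\Big).$$
\end{proposition}

\begin{proof}
Take an amplifier of length $N$ and put $t=2/a$. By Lemma \ref{Amplify},
\begin{equation}\label{expand}
m(J)^2\ll\frac1{|\cP|^{2t}}\sum_{p_1,\dots,p_{2t}\in\cP}\big\langle T_{p_1^a}\cdots T_{p_{2t}^a}h,h\big\rangle.
\end{equation}
By \eqref{Deligne}, each product of Hecke operators here has norm at most $16$ on functions of mean zero. Its eigenvalue on constants is $O(N^2)$. The proportion of tuples with a repeated prime is $O(1/|\cP|)$. By \eqref{hnorms}, these tuples contribute
$$\ll\frac{\log N}{N}\big(\|h\|_2^2+N^2\|h\|_1^2\big)\ll\frac{\log N}N\,(1+JN^2r^2)\,m(J).$$

For a tuple of distinct primes, the product is $T_n$ with $n=(p_1\cdots p_{2t})^a\in(N^4,16N^4]$. Each $n$ arises at most $24$ times, and $n$ is a square if $a=2$. The caps $B(\xi_j,2r)$ have measure $r^2$, so
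$$\langle\rho(\alpha)h,h\rangle\leq\sum_{\substack{i,j\leq J\\|\alpha\cdot\xi_j-\xi_i|\leq4r}}\sqrt{\mu_i\mu_j}.$$
Apply Lemma \ref{Counting} with $M=4N^2$ and $\Delta=4r$, which is allowed since $N^2\geq K$. For each pair $(i,j)$, the total number of $\alpha$ that occur is $O(N^8r^2)$ if $a=1$, and $O(N^6r^2\log N)$ if $a=2$. In both cases it is $O(N^{2t+4}r^2\log N)$, with no logarithm when $t=2$. Each $\alpha$ has weight $O(|\cP|^{-2t}N^{-2})$ in \eqref{expand}. Hence the tuples of distinct primes contribute
$$\ll(\log N)^4N^2r^2\Big(\sum_{j\leq J}\sqrt{\mu_j}\Big)^2\leq(\log N)^4JN^2r^2\,m(J).$$
Dividing by $m(J)>0$ proves the claim.
\end{proof}

With $N=\sqrt K$, Proposition \ref{Geometric} already gives $\sum_j\mu_j^2\ll K^{-1}(\log K)^8$. It leaves open the possibility that $\mu$ is spread evenly over about $K$ cells. We exclude this next.

\subsection{Spectral estimate}

Put $\delta=1/4000$, and in this subsection let $\cA$ be an amplifier of length $N=K^{1/4}$. Let $\mathcal B$ be an orthonormal basis of Hecke eigenfunctions for the $\bigo^\times$-invariant part of $\bigoplus_{1\leq k\leq2K}H_k$. For $\phi\in\mathcal B$, let
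$$A_\phi=\frac1{|\cP|}\sum_{p\in\cP}\lambda_\phi(p^a)$$
be its eigenvalue under $\cA$. By \eqref{Deligne}, $|A_\phi|\leq3$.

\begin{lemma}\label{Density}
The set $\mathcal E=\{\phi\in\mathcal B:|A_\phi|\geq K^{-\delta}\}$ has $O(K^{1/12})$ elements.
\end{lemma}

\begin{proof}
Let $s=160$, and let $\mathcal N$ be the set of products of $s$ distinct primes in $\cP$. Its elements are odd and at most $X=(2N)^s\asymp K^{40}$. By multiplicativity, Lemma \ref{Lifts}, and \eqref{Deligne},
$$(|\cP|A_\phi)^s=s!\sum_{n\in\mathcal N}\lambda_{\pi_\phi^{(a)}}(n)+O(|\cP|^{s-1}).$$
Since $K^{s\delta}=K^{1/25}=o(|\cP|)$, for $\phi\in\mathcal E$ the sum over $n$ has absolute value $\gg|\cP|^sK^{-s\delta}$.

By Lemma \ref{Lifts}, the $\pi_\phi^{(a)}$ are distinct elements of $\mathfrak F_{a+1}(Q)$ with $Q\ll K^2$. As $a+1\leq3$ and $Q^{18}\ll X$, Theorem \ref{LargeSieve} gives
$$|\mathcal E|\,|\cP|^{2s}K^{-2s\delta}\ll_\varepsilon K^\varepsilon X|\cP|^s.$$
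We have $X\ll|\cP|^s(\log K)^s$. Hence $|\mathcal E|\ll_\varepsilon K^{2/25+2\varepsilon}$, and $2/25<1/12$.
\end{proof}

\begin{proposition}\label{Spectral}
We have $m(K^{5/4})\ll K^{-2\delta}$.
\end{proposition}

\begin{proof}
Take $J=K^{5/4}$, so that $Jr^2=K^{-3/4}$. We first majorize $h$ by a polynomial. Consider the kernel
$$D(\xi,\zeta)=\frac1{K^2}\Big(\sum_{0\leq k<K}(2k+1)P_k(\langle\xi,\zeta\rangle)\Big)^2.$$
It is nonnegative, has degree less than $2K$, and has integral $1$ in each variable. By \eqref{Legendre}, $D(\xi,\zeta)\geq\frac9{16}K^2$ when $|\xi-\zeta|\leq r$. Put $h_1(\xi)=\int D(\xi,\zeta)h(\zeta)\,d\zeta$. Then $h_1\in\bigoplus_{k\leq2K}H_k$, and $\|h_1\|_q\leq\|h\|_q$ for all $q\geq1$. If $\xi\in B(\xi_j,2r)$, then $B(\xi,r)\cap B(\xi_j,2r)$ has measure $\gg r^2$. Hence $h\ll h_1$ pointwise.

The eigenvalue of $\cA$ on constants is $O(N)$. Since $\cA$ preserves nonnegativity, Lemma \ref{Amplify} gives
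$$m(J)^2\ll\|\cA h_1\|_2^2\ll N^2\|h\|_1^2+K^{-2\delta}\|h\|_2^2+\sum_{\phi\in\mathcal E}|\langle h_1,\phi\rangle|^2.$$
By H\"older's inequality, \eqref{Sogge}, and \eqref{hnorms}, for each $\phi\in\mathcal B$ we have
$$|\langle h_1,\phi\rangle|^2\leq\|h\|_{6/5}^2\|\phi\|_6^2\ll K^{-1/2}K^{1/3}m(J)=K^{-1/6}m(J).$$
Using \eqref{hnorms} again and Lemma \ref{Density}, we conclude that
\[m(J)\ll K^{-1/4}+K^{-2\delta}+K^{-1/12}\ll K^{-2\delta}.\qedhere\]
\end{proof}

\subsection{Final estimates}\label{Final}

\begin{proof}[Proof of Theorem \ref{Nonconcentration}]
Proposition \ref{Geometric} with $N=K^{(1+\delta)/2}$ gives
\begin{equation}\label{mJ}
m(J)\ll(\log K)^4\big(K^{-(1+\delta)/2}+JK^{-1+\delta}\big).
\end{equation}
The two terms are equal at $J_0=K^{(1-3\delta)/2}$. We split the sum in \eqref{Qcells} into three ranges. First,
$$\sum_{j\leq J_0}\mu_j^2\leq m(J_0)^2\ll(\log K)^8K^{-1-\delta}.$$
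Next, for $j>J_0$, monotonicity and \eqref{mJ} give $\mu_j\leq m(j)/j\ll(\log K)^4K^{-1+\delta}$. By Proposition \ref{Spectral},
$$\sum_{J_0<j\leq K^{5/4}}\mu_j^2\ll(\log K)^4K^{-1+\delta}\,m(K^{5/4})\ll(\log K)^4K^{-1-\delta}.$$
Finally, $\mu_j\leq1/j$ and $\sum_j\mu_j=1$, so the terms with $j>K^{5/4}$ contribute at most $K^{-5/4}$. Since $\eta<\delta$, we obtain $Q_\psi(1/K)\ll K^{-1-\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
Let $\psi$ be $\psi_1$ or $\psi_2$. By Proposition \ref{Reduction} and Theorem \ref{Nonconcentration}, for all $K\geq1$,
$$\frac1K\sum_{k\leq K}w_k(\psi)\ll K^{-\eta}+\Big(\frac K\ell\Big)^{\eta}.$$
Summing over the powers of two $K\leq4\ell$ gives two bounded geometric series. Hence $W(\psi)\leq C$ for an absolute constant $C$. By Proposition \ref{NormFormula},
$$\int_{S^3}|\Psi|^2\,d\nu\leq C\|\nu\|_*$$
for every finite positive measure $\nu$. Both upper bounds now follow from Proposition \ref{SurfaceMeasure} and the invariance of $\|\cdot\|_*$ under isometries. The lower bound is Proposition \ref{LowerBound}.
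\end{proof}

\section{Proof of Theorem \ref{GeodesicTheorem}}\label{ProofGeodesic}

Let $\mathcal B_\ell$ be an orthonormal basis of real Hecke eigenfunctions for the $\bigo^\times$-invariant part of $H_\ell$, and put $\Psi_\psi=\iota(\psi\otimes\psi)$. Since $|\mathcal B_\ell|\leq d$, it suffices to show that
\begin{equation}\label{goal}
\sum_{\psi\in\mathcal B_\ell}\|\Psi_\psi|_\gamma\|_{L^2}^2\gg d\log\ell.
\end{equation}
Let $X=\ell^{1/10}$, and let $\mathcal N$ be the set of odd squarefree $n\leq X$.

A nonreal $\alpha\in\bigo(n)$ has imaginary part of length at least $\frac12$. So $|\chi_\ell(\alpha/\sqrt n)|\leq2\sqrt n$ by \eqref{character}. Hence, for odd $n$, the trace of $T_n$ on $H_\ell$ is $d/(12\sqrt n)+O(n^2)$ if $n$ is a square, and $O(n^2)$ otherwise. By \eqref{HeckeRelation}, for $m,n\in\mathcal N$,
$$\sum_{\psi\in\mathcal B_\ell}\lambda_\psi(m)\lambda_\psi(n)=\mathbf 1_{m=n}\,\frac{d\,\sigma(n)}{12n}+O(X^4).$$
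As $X^5=o(d)$, the vectors $\big(\sqrt{12n/(d\sigma(n))}\,\lambda_\psi(n)\big)_{\psi}$, for $n\in\mathcal N$, have Gram matrix of norm at most $2$ when $\ell$ is large. Therefore, for every $g\in S^3$,
\begin{equation}\label{Bessel}
\sum_{\psi\in\mathcal B_\ell}|\Psi_\psi(g)|^2\gg\sum_{n\in\mathcal N}\frac{n}{d\,\sigma(n)}\Big|\sum_{\psi\in\mathcal B_\ell}\lambda_\psi(n)\Psi_\psi(g)\Big|^2\gg\sum_{n\in\mathcal N}\frac1{\sigma(n)}\Big|\sum_{\alpha\in\bigo(n)}\chi_\ell\Big(\frac{\alpha g}{\sqrt n}\Big)\Big|^2.
\end{equation}
In the last step we used that the inner sum over $\psi$ equals $\sqrt d\,\tr(T_n\rho_\ell(g))$.

Now let $g=e^{\qi t}$, and let $r_2(n)$ be the number of elements of $\Z[\qi]$ of norm $n$. If $\alpha\in\bigo(n)$ is not in $\Z[\qi]$, then the component of $\alpha g$ in $\R\qj+\R\qk$ has length at least $\frac12$. By \eqref{character}, all such $\alpha$ together contribute $O(n^{5/2})$ to the last inner sum in \eqref{Bessel}. If $\alpha=\sqrt n\,e^{\qi\theta_\alpha}\in\Z[\qi]$, then the summand is the Dirichlet kernel $\sum_{|j|\leq\ell}e^{2ij(t+\theta_\alpha)}$. The inner product in $L^2(\gamma)$ of the summands for $\alpha$ and $\alpha'$ is thus
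$$\frac{\sin(d(\theta_\alpha-\theta_{\alpha'}))}{\sin(\theta_\alpha-\theta_{\alpha'})}.$$
This equals $d$ if $\alpha'=\pm\alpha$. Otherwise it is at most $n$ in absolute value, because $n\sin(\theta_\alpha-\theta_{\alpha'})$ is a nonzero integer. So the terms from $\Z[\qi]$ have a sum of squared norm $2d\,r_2(n)+O(n\,r_2(n)^2)$. Since $n^5=o(d)$, the full inner sum has squared norm $\gg d\,r_2(n)$ in $L^2(\gamma)$.

Integrating \eqref{Bessel} over $\gamma$, we get
$$\sum_{\psi\in\mathcal B_\ell}\|\Psi_\psi|_\gamma\|_{L^2}^2\gg d\sum_{n\in\mathcal N}\frac{r_2(n)}{\sigma(n)}.$$
The Dirichlet series of $n\,r_2(n)/(4\sigma(n))$ over odd squarefree $n$ is the Dedekind zeta function of $\Q(\sqrt{-1})$ times an Euler product that converges absolutely for $\operatorname{Re}(s)>\frac12$ and is positive at $s=1$. Hence the last sum is $\gg\log X$. This proves \eqref{goal}, and with it Theorem \ref{GeodesicTheorem}. \qed

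\end{document}
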